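\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\PP}{\mathbb{P}^{1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Rational Maps Whose Multipliers Lie In A $p$-adic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Eremenko and van Strien showed that a rational map with only real multipliers is a Latt\`{e}s map or has its Julia set in a circle. We solve the corresponding problem at the finite places, for maps defined over number fields, in every degree and at every prime. All multipliers lie in one finite extension of $\mathbb{Q}_p$ exactly when the map is a power, Chebyshev or Latt\`{e}s map, or its $p$-adic Julia set lies in the projective line over a local field, or it is conjugate to a map with purely inseparable good reduction. The proof rests on a theorem about repetitions in the multiplier spectrum. That theorem also shows that every complex rational map of degree $d$, other than a power, Chebyshev or Latt\`{e}s map, has at least $d^n/n^{C}$ distinct multipliers in each large period $n$.
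\end{abstract}

\section{Introduction}

Let $f$ be a rational function of degree $d\ge 2$ in characteristic zero, and write $f^n$ for its $n$th iterate and $\Fix(f^n)$ for the set of fixed points of $f^n$. For $x\in\Fix(f^n)$, the derivative $(f^n)'(x)$ does not depend on the choice of coordinate, and is called a \textbf{multiplier} of $f$. Only finitely many cycles are parabolic, and their multiplicities are bounded independently of $n$, so $\#\Fix(f^n)=d^n+O(1)$.

For most maps the multipliers generate a very large field, and one would like to list the maps for which they do not. Three families are classical.

\begin{defn}We call $f$ \textbf{exceptional} if it is conjugate to $z^{\pm d}$, to a Chebyshev polynomial or its negative, or to a Latt\`{e}s map. Equivalently, $f$ is postcritically finite with parabolic orbifold. This property holds for $f$ if and only if it holds for an iterate.\end{defn}

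The multipliers of an exceptional map are integers in an imaginary quadratic field. Milnor~\cite{Mil} asked about the converse, and Ji and Xie~\cite{JX} proved it. Huguin~\cite{Hug} then showed that $f$ is exceptional as soon as its multipliers lie in a number field. Ji, Xie and Zhang~\cite{JXZ} showed that the characteristic exponents of any other map span an infinite-dimensional space over $\Q$. For local fields, the archimedean case is known:

\begin{thm}\cite{EvS} If all repelling cycles of $f\in\C(z)$ have real multipliers, then $f$ is a Latt\`{e}s map or its Julia set is contained in a circle.\end{thm}

We give the answer at the finite places, where to our knowledge it was not known. Fix a prime $p$ and embeddings of $\Qbar$ in $\C$ and in $\C_p$. A \textbf{$p$-adic field} will mean a finite extension of $\Q_p$ inside $\C_p$.

\begin{thm}\label{intromain}Let $f\in\Qbar(z)$ have degree $d\geq2$. There is a $p$-adic field containing all multipliers of $f$ if and only if one of the following holds:
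\begin{enumerate}
\item $f$ is exceptional;
\item the Berkovich Julia set of $f$ over $\C_p$ is contained in $\PP(L)$ for some $p$-adic field $L$;
\item some conjugate of $f$ has good reduction, and its reduction is purely inseparable.
\end{enumerate}\end{thm}

The third case has no archimedean counterpart. It comes from a well-known property of lifts of Frobenius; compare~\cite{Xie}.

\begin{ex}\label{frob}Suppose that $f\in L(z)$ has purely inseparable good reduction $\bar f$. Then $\bar f$ is a power of Frobenius composed with a M\"{o}bius map over a finite field. After an unramified extension of $L$, we therefore have $\bar f^{k}(z)=z^q$ for some $k$, where $q$ is the order of the residue field. The fixed points of $\bar f^n$ are simple, so reduction is injective on $\Fix(f^n)$. Hence each element of $\Gal(\overline L/L)$ acts on $\Fix(f^n)$ as a power of $f^k$. It preserves every cycle, and so every multiplier lies in $L$.\end{ex}

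For a given $f$, the second and third cases occur at only finitely many primes. At every other prime the multipliers of a non-exceptional map have unbounded local degree, since $\Q_p$ has finitely many extensions of each degree. This strengthens Huguin's theorem for maps over $\Qbar$.

If $f$ and its multipliers are defined over $L$, then periodic points that are conjugate over $L$ have the same multiplier. We will show that such coincidences are rare, and that nearly all of them are accounted for by one curve of small degree.

\begin{thm}\label{main}Let $f\in\Qbar(z)$ be non-exceptional of degree $d$. There is a constant $C$ with the following property. For all large $n$ there are a curve $\Gamma_n\subset\PP\times\PP$ over $\Qbar$, possibly reducible, of bidegree at most $(n^C,n^C)$, and a set $E_n$ of at most $n^Cd^{n/2}$ points, such that for every $x\in\Fix(f^n)\setminus E_n$:
\begin{enumerate}
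\item if $y\in\Fix(f^n)$ and $(f^n)'(y)=(f^n)'(x)$, then $(f^i(x),f^j(y))\in\Gamma_n$ for some $i,j$;
\item there are at most $n^C$ such points $y$.
\end{enumerate}\end{thm}

Before turning to the method, we draw a consequence over $\C$.

\begin{cor}\label{count}Let $f\in\C(z)$ be non-exceptional of degree $d$. There is a constant $C$ such that, for all large $n$, the fixed points of $f^n$ have at least $d^n/n^C$ distinct multipliers.\end{cor}

\begin{proof}Over $\Qbar$ this is immediate from part (2) of Theorem~\ref{main}. In general, let $V$ be the $\Qbar$-Zariski closure of $f$ in the space $\Rat_d$ of maps of degree $d$. The exceptional maps form a constructible set defined over $\Q$, because there are finitely many parabolic signatures and being a self-cover of an orbifold with given signature is a first-order condition. This set misses the generic point of $V$, so it misses some point of $V(\Qbar)$. The polynomial whose roots are the multipliers of $f^n$ is monic with coefficients regular on $\Rat_d$. Specializing cannot increase its number of distinct roots.\end{proof}

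Since there are only $O(d^n/n)$ cycles, this is optimal up to the value of $C$.

We prove Theorem~\ref{main} at a complex place. The logarithm of the modulus of a multiplier is a sum of $n$ terms along the cycle. As $x$ runs over its Galois conjugates, this sum has variance of order $n$, by a theorem of Zdunik~\cite{Zdu}. If no pair of points from the cycles of $x$ and $y$ lies on $\Gamma_n$, then the sums for $x$ and $y$ are almost uncorrelated, so they cannot be equal. Equidistribution of Galois orbits was first applied to Milnor's question by Huguin. Here we need it in two variables, with an error small enough to be summed over $n^2$ pairs.

The exponent $C$ depends on $f$, and we do not show that the multiplicities in Theorem~\ref{main} are bounded. Heights are essential to our argument, and we do not claim Theorem~\ref{intromain} for maps with transcendental coefficients, except for those with a $p$-adically repelling cycle (Proposition~\ref{repelling}).

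Section~\ref{proof} contains the proof of Theorem~\ref{main}. In Section~\ref{padic} we apply it to prove Theorem~\ref{intromain}.

\section{Proof}\label{proof}

Let $K\subset\C$ be a number field containing $\sqrt{-1}$ and the coefficients of $f$. The letter $C$ denotes positive constants, which may change from line to line and depend only on $f$ and the fields we have fixed. Let $\mu$ be the measure of maximal entropy of $f$ on $\PP(\C)$, and let $\delta\le1$ be the chordal distance. For $z\in(\PP\times\PP)(\Qbar)$, we write $\E_z$ for the average over the $\Gal(\Qbar/K)$-orbit of $z$.

We use the canonical local heights of~\cite[Chapter 10]{BR}. Choose a homogeneous lift $F$ of $f$ over $K$, and write $F^m=(P_m,Q_m)$. At each place $v$ of $K$, the function $G_v(Z)=\lim d^{-m}\log\|F^m(Z)\|_v$ satisfies
\[G_v\circ F=dG_v,\qquad \bigl|G_v(Z)-\log\|Z\|_v\bigr|\le c_v,\]
with $c_v=0$ for almost all $v$. For a binary form $s$ of degree $N$, put $\|s\|_v(x)=|s(Z)|_ve^{-NG_v(Z)}$, where $Z$ lifts $x$. We treat forms of bidegree $(N,N)$ in the same way. Preperiodic points have canonical height zero. So if $z$ is a pair of preperiodic points and $s$ is a form over $K$ with $s(z)\neq0$, then
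\begin{equation}\label{product}\sum_v [K_v:\Q_v]\,\E_z\log\|s\|_v=0.\end{equation}
At the place given by $K\subset\C$, which has local degree $2$, we omit the subscript.

The next statement is a quantitative case of Yuan's equidistribution theorem~\cite{Yua}. Estimates of this kind are due to Favre and Rivera-Letelier~\cite{FRL} in dimension one, and to Yap~\cite{Yap} for polarized maps in any dimension. We give a direct proof of the version we need, following the principle of small sections of Szpiro, Ullmo and Zhang~\cite{SUZ}.

\begin{prop}\label{equi}Let $R\ge2$, and let $h:\PP(\C)^2\to[-1,1]$ be $R$-Lipschitz in each variable. There is a curve $\Gamma$ defined over $K$, of bidegree at most $(CR^{12},CR^{12})$, such that every pair $z\notin\Gamma$ of preperiodic points satisfies
\[\Bigl|\E_zh-\int h\,d(\mu\times\mu)\Bigr|\le C/R.\]\end{prop}

\begin{proof}Let $D=d^m$ be the least power of $d$ with $D\ge R^6$, and put $N=D^2-1$ and $k=\lceil RD\rceil$. We construct two bases for the forms of degree $N$.

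The first is defined over $K$, and consists of the $D^2$ forms
\[P_m^iQ_m^{D-1-i}X^jY^{D-1-j},\qquad 0\le i,j<D.\]
They are independent. Indeed, suppose $\sum r_iP_m^iQ_m^{D-1-i}=0$ with each $r_i$ a form of degree $D-1$. Then $P_m$ divides $r_0$, so $r_0=0$, and we may divide by $P_m$ and repeat. Each form $b$ in this basis satisfies $\|b\|_v\le e^{2c_vD}$ everywhere.

The second is defined over $\C$, and most of its members will be concentrated near one point. Choose $Z_0,\ldots,Z_N$ in the compact set $\{G=0\}\subset\C^2$ maximizing $|\det(b_i(Z_j))|$, where $(b_i)$ is the first basis. By Cramer's rule, the Lagrange forms $l_j$ defined by $l_j(Z_j)=1$ and $l_j(Z_i)=0$ for $i\ne j$ satisfy $\|l_j\|\le1$. We declare them orthonormal. The resulting Hermitian norm satisfies
\[\sup\|s\|\le D|s|_2,\qquad |s|_2\le D\sup\|s\|.\]

Put $\rho=R^{-2}$, and partition the sphere into at most $CR^4$ cells, each within distance $\rho$ of a chosen center. Consider a cell with center $c$, and let $w$ be a coordinate obtained by rotating the sphere so that $w(c)=0$. Then $\delta(\cdot,c)\le|w|$ everywhere, and $|w|\le2\rho$ on the cell. Let $V_c$ be spanned by those $l_j$ for which $Z_j$ lies over the cell. Let $W_c\subset V_c$ be the subspace of forms vanishing to order at least $k+1$ at $w=\infty$. If $s\in W_c$ and $|s|_2=1$, then $sw^k$ is again a form in $V_c$, and $|sw^k|_2\le(2\rho)^k$. Therefore
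\begin{equation}\label{decay}\|s\|(x)\le De^{-k}\qquad\text{whenever }\delta(x,c)\ge6\rho.\end{equation}
Extend an orthonormal basis of each $W_c$ to one of $V_c$. Together these give an orthonormal basis $(u_\alpha)$, in which each $u_\alpha$ has a center $c_\alpha$. Call $\alpha$ localized if $u_\alpha\in W_{c_\alpha}$. The proportion of indices that are not localized is at most $CR^4(k+1)/D^2\le C/R$.

Put $t_{\alpha\beta}=h(c_\alpha,c_\beta)$ if both indices are localized, and $t_{\alpha\beta}=-1$ otherwise. Let $\bar t$ be the mean of the $t_{\alpha\beta}$, and $\bar h$ the mean of all the $h(c_\alpha,c_\beta)$. Then $\bar t\ge\bar h-C/R$. At every point $z$ we have
\begin{equation}\label{peak}e^{kt_{\alpha\beta}/2}\,\|u_\alpha\otimes u_\beta\|(z)\le D^2e^{k(h(z)+12/R)/2}.\end{equation}
This is clear if $t_{\alpha\beta}=-1$. Otherwise it follows from the Lipschitz bound when both coordinates of $z$ are within $6\rho$ of the respective centers, and from~\eqref{decay} when one is not.

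We now apply the box principle. Let $g=[K:\Q]$ and $B=\lceil(4e^{k(1-\bar t)})^{1/g}\rceil$, and fix an integral basis of $K$. Consider the combinations of the $D^4$ forms $b_i\otimes b_j$ whose coefficients have coordinates in $\{0,\ldots,B\}$. There are $(B+1)^{gD^4}$ of them, and their coefficients in the basis $(u_\alpha\otimes u_\beta)$ have modulus at most $H=Be^{CD}$. For each $(\alpha,\beta)$, divide the square $[-H,H]^2\subset\C$ into $\lceil e^{k(1-t_{\alpha\beta})/2}\rceil^2$ equal squares. This makes at most $(4e^{k(1-\bar t)})^{D^4}$ boxes, so two combinations lie in the same box. Their difference is a form $s\ne0$ over $K$ whose $(\alpha,\beta)$ coefficient has modulus at most $3He^{k(t_{\alpha\beta}-1)/2}$. By~\eqref{peak},
\[\log\|s\|\le\log B+\tfrac k2\bigl(h+12/R-1\bigr)+CD.\]
At the other archimedean places $\log\|s\|_v\le\log B+CD$, and at the finite places $\log\|s\|_v\le4c_vD$. If $z$ is a preperiodic pair with $s(z)\ne0$, then~\eqref{product} gives
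\[0\le g\log B+k\bigl(\E_zh+12/R-1\bigr)+CD\le k\bigl(\E_zh-\bar t+C/R\bigr).\]
Thus $\E_zh\ge\bar h-C/R$. Repeat the argument for $-h$ with the same centers, and let $\Gamma$ be the zero set of the product of the two forms. Then $|\E_zh-\bar h|\le C/R$ for preperiodic pairs off $\Gamma$.

It remains to identify $\bar h$. Take the Galois orbit of a periodic point with nonzero multiplier, and let $\nu_j$ be the probability measure on its preimages under $f^j$, counted with multiplicity. Then $\nu_j\to\mu$ by~\cite{Lyu}. Since $\mu$ has no atoms, the closed set $\Gamma$ is null for $\mu\times\mu$, so $(\nu_j\times\nu_j)(\Gamma)\to0$. Each $\nu_j\times\nu_j$ is a convex combination of averages $\E_z$. Letting $j\to\infty$ gives $|\int h\,d(\mu\times\mu)-\bar h|\le C/R$.\end{proof}

Let $f^\#$ be the norm of the derivative of $f$ in the spherical metric. It is a Lipschitz function, and its product along a cycle is the modulus of the multiplier. Put $\phi=\log f^\#$. We need the following known results.

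\begin{thm}\label{variance}\cite{DS,PUZ,Zdu} There is $\eta>0$ such that $\mu\{f^\#\le t\}\le Ct^\eta$ for all $t>0$. The correlations
\[\kappa(\ell)=\int\phi\cdot(\phi\circ f^\ell)\,d\mu-\Bigl(\int\phi\,d\mu\Bigr)^2\]
are absolutely summable. If $f$ is not exceptional, then the asymptotic variance $\Sigma=\kappa(0)+2\sum_{\ell\ge1}\kappa(\ell)$ is positive.\end{thm}

For the last assertion, $\Sigma=0$ means that $\phi$ is cohomologous to a constant in $L^2(\mu)$~\cite{PUZ}, and Zdunik proved that this forces $f$ to be postcritically finite with parabolic orbifold.

\begin{proof}[Proof of Theorem~\ref{main}]We first remove the singularities of $\phi$. Put $\phi_n=\max(\phi,-A\log n)$, where $A$ is a constant so large that, for large $n$,
\[\mu\{f^\#\le2n^{-A}\}\le n^{-5},\qquad\|\phi-\phi_n\|_{L^2(\mu)}\le n^{-1}.\]
Let $\psi=\phi_n-\int\phi_n\,d\mu$, so that $|\psi|\le C\log n$. Let $\chi$ be a function with values in $[0,1]$, equal to $1$ where $f^\#\le n^{-A}$ and to $0$ where $f^\#\ge2n^{-A}$. We can arrange that both $\psi$ and $\chi$ are $Cn^A$-Lipschitz.

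Suppose that the supremum norm and Lipschitz constant of a test function are bounded by a fixed power of $n$. After scaling, Proposition~\ref{equi} gives a curve, with bidegree bounded by a fixed power of $n$, off which the error is at most $n^{-5}$.

We apply this first to $\psi(x)\psi(y)$, whose integral is zero. We obtain a curve $\Gamma'$ of bidegree at most $(M,M)$, where $M\ge n$ is a fixed power of $n$. Put $\ell_0=\lfloor\log_dM\rfloor$. For $\ell>\ell_0$ the graph of $f^\ell$ cannot be a component of $\Gamma'$, so it meets $\Gamma'$ in at most $M(1+d^\ell)$ points. Let $E_n$ consist of those $x\in\Fix(f^n)$ for which
\[(f^i(x),f^{i+\ell}(x))\in\Gamma'\quad\text{for some $i$ and some $\ell_0<\ell\le n/2$}.\]
Then $\#E_n\le n^Cd^{n/2}$.

Next we apply it to $\chi(x)$, to $\chi(y)$, and to $\psi(x)\psi(f^\ell(x))$ for $0\le\ell\le\ell_0$. Since $\ell_0=O(\log n)$, their Lipschitz constants are at most $n^C$. Let $\Gamma_n$ be the union of $\Gamma'$ and the resulting curves.

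Let $x\in\Fix(f^n)\setminus E_n$ and $y\in\Fix(f^n)$ have the same multiplier. Write $x_i=f^i(x)$ and $y_j=f^j(y)$, with indices modulo $n$, and suppose that no $(x_i,y_j)$ lies on $\Gamma_n$. We view
\[S=\sum_i\psi(x_i),\qquad S'=\sum_j\psi(y_j)\]
as functions on the Galois orbit of $(x,y)$, and write $\E$ for the average over it. This orbit maps, with fibers of constant size, onto the Galois orbit of each $(x_i,y_j)$ and of each $(x_i,x_j)$.

Every conjugate pair again has equal multipliers. So $S=S'$ unless $f^\#\le n^{-A}$ at one of the $2n$ points. The estimates for $\chi$ show that this happens for a proportion at most $4n^{-4}$ of the conjugates. Hence
\begin{equation}\label{equal}\E(S^2)-\E(SS')=O(n^{-4}\cdot n^2\log^2n)=o(1).\end{equation}
Each of the $n^2$ terms of $\E(SS')$ has modulus at most $n^{-5}$, so $\E(SS')=o(1)$. Because $x\notin E_n$, the same bound holds for each term $\E(\psi(x_i)\psi(x_j))$ of $\E(S^2)$ in which the cyclic distance $\ell$ between $i$ and $j$ exceeds $\ell_0$. For $\ell\le\ell_0$ we use $(x_i,y_0)\notin\Gamma_n$ and the Cauchy--Schwarz inequality to get
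\[\E\bigl(\psi(x_i)\psi(x_{i+\ell})\bigr)=\int\psi\cdot(\psi\circ f^\ell)\,d\mu+O(n^{-5})=\kappa(\ell)+O(1/n).\]
Since $\ell_0\to\infty$ and $\ell_0=O(\log n)$, adding the terms gives $\E(S^2)=n(\Sigma+o(1))$. For large $n$ this contradicts~\eqref{equal}, and part (1) follows.

Finally, add to $E_n$ the cycles in $\Fix(f^n)$ that contain a point $a$ with $\{a\}\times\PP\subset\Gamma_n$. This adds at most $n^C$ points. For the remaining $x$, each line $\{x_i\}\times\PP$ meets $\Gamma_n$ in at most $n^C$ points, so part (1) implies part (2).\end{proof}

\section{Multipliers In A $p$-adic Field}\label{padic}

From now on $|\cdot|$ is the absolute value of $\C_p$, and $J$ is the Berkovich Julia set. We recall the following facts, largely due to Rivera-Letelier; see~\cite{BR,Ben}.

\begin{prop}\label{facts}Let $f\in\C_p(z)$ have degree at least $2$.
\begin{enumerate}
\item The set $J$ is the support of the equilibrium measure, and the backward orbit of any point of $J$ is dense in $J$. If no conjugate of $f$ has good reduction, then $J$ has no isolated points.
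\item A classical periodic point lies in $J$ if and only if it is repelling. If there is no such point, then $J$ contains a periodic point of type II at which the return map has degree at least $2$.
\item Call the components of the complement of a type II point $\zeta$ its residue disks. Each is mapped either onto a residue disk at $f(\zeta)$, as prescribed by the reduction of $f$ at $\zeta$, or onto the whole Berkovich line. Only finitely many are of the second kind, and we call these bad.
\item A fixed Fatou component on which $f$ is not injective is the immediate basin of an attracting fixed point.
\end{enumerate}\end{prop}

There are three cases to consider. We begin with maps that have a repelling cycle, for which Theorem~\ref{main} is not needed. As in~\cite{EvS,JX}, we look at cycles that follow homoclinic orbits.

\begin{prop}\label{repelling}Let $L$ be a $p$-adic field, and suppose that $f\in L(z)$ has a classical repelling periodic point and has all its multipliers in $L$. Then $J\subset\PP(L')$ for some $p$-adic field $L'$.\end{prop}

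\begin{proof}B\'{e}zivin~\cite{Bez} showed that such a map has infinitely many repelling cycles. Choose one that meets no critical orbit. After iterating, enlarging $L$ and conjugating, it is a fixed point at $0$, with multiplier $\lambda$. The linearizing series $\Psi(t)=t+\cdots\in L[[t]]$ extends to a meromorphic function on $\C_p$ through the equation $\Psi(\lambda t)=f(\Psi(t))$. By our choice of cycle its zeros are simple. Every iterated preimage of $0$ has preimages arbitrarily near $0$, and so has the form $\Psi(\lambda^{-j}u)$ for a zero $u$ of $\Psi$. In particular $\Psi$ has a zero $v\ne0$, which is algebraic over $L$. For each zero $u$, let $g_u$ be the analytic germ with $g_u(0)=u$ and $\Psi\circ g_u=\Psi$.

The germ $g_v$ is not affine. If it were $\alpha t+v$, then $\Psi$ would be invariant under this map, and by the functional equation also under $\alpha t+\lambda v$. It would then have period $(\lambda-1)v$, and so infinitely many zeros in a bounded set. We may therefore write
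\[g_v'(t)/g_v'(0)=1+ct^r+\cdots,\qquad c\ne0,\quad r\ge1.\]

Let $u$ be any zero. For large $a$ and $b$, the maps $\lambda^{-a}g_u$ and $\lambda^{-b}g_v$ are contractions of a fixed small disk about $0$. So that disk contains a solution of
\[s=\lambda^{-a}g_u(t),\qquad t=\lambda^{-b}g_v(s).\]
Then $f^a(\Psi(s))=\Psi(t)$ and $f^b(\Psi(t))=\Psi(s)$, and the multiplier of $f^{a+b}$ at $\Psi(s)$ is $\lambda^{a+b}/(g_u'(t)g_v'(s))$. Hence $g_u'(t)g_v'(s)\in L$. As $L$ is closed, letting $b\to\infty$ gives $g_u'(0)g_v'(\lambda^{-a}u)\in L$. Letting $a\to\infty$ as well gives $g_u'(0)g_v'(0)\in L^\times$. It follows that
\[cu^r=\lim_{a\to\infty}\lambda^{ar}\Bigl(\frac{g_v'(\lambda^{-a}u)}{g_v'(0)}-1\Bigr)\in L.\]
This applies to $u=v$ too, so $(u/v)^r\in L$ for all zeros $u$. Since $L^\times/L^{\times r}$ is finite, all zeros lie in one $p$-adic field $L'\supset L$. The backward orbit of $0$ is then contained in the compact set $\PP(L')$, and so is its closure $J$.\end{proof}

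Next we treat bad reduction without repelling cycles. We will find many periodic points that are highly ramified over $\Q_p$, in the annulus given by the following lemma.

\begin{lem}\label{annulus}Suppose that $f\in\Qbar(z)$ has no classical repelling periodic point and no conjugate with good reduction. After replacing $f$ by an iterate and conjugating over $\Qbar$, there are $k\ge2$ and $s_0>0$ such that $|f(z)|=|z|^k$ on the annulus $0<\log|z|<s_0$, and this Berkovich annulus meets $J$.\end{lem}

\begin{proof}We may assume that $f$ fixes a type II point $\zeta\in J$, with reduction $\bar f$ of degree at least $2$. Let $\mathcal D$ be the set of residue disks at $\zeta$ that meet $J$.

Suppose first that $\mathcal D$ is finite. We have $\bar f^{-1}(\mathcal D)\subset\mathcal D$, so $\bar f$ permutes $\mathcal D$ and is totally ramified at each of its members. Since $\zeta$ is not isolated in $J$, one member contains Julia points accumulating at $\zeta$. Pass to an iterate whose reduction fixes it, and choose a coordinate in which it is $\{|z|>1\}$. Any small $s_0$ will now do.

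Suppose instead that $\mathcal D$ is infinite. Each member contains an iterated preimage of $\zeta$, so some iterate of $f$ maps it onto a bad disk. Thus one bad disk $D_0$ is the image of infinitely many residue disks under iterates of $f$. Choose $\zeta'\in D_0$ with $f(\zeta')=\zeta$. All but finitely many residue disks at $\zeta$ are images of residue disks at $\zeta'$ lying inside $D_0$. Hence there are a residue disk $D'\subset D_0$ at $\zeta'$ and an iterate $g$ of $f$ with $g(D')=D_0$.

Choose a coordinate in which $D_0=\{|z|<1\}$ and $D'=\{|z|<r_1\}$, with $r_1<1$. By Rouch\'{e}'s theorem $g$ has a fixed point in $D'$, which we move to $0$. Write $g=\sum_{i\ge1}a_iz^i$ and $m(r)=\max|a_i|r^i$. The ratio $m(r)/r$ is nondecreasing and tends to $1/r_1>1$ as $r\to r_1$. It is at most $1$ for small $r$, because $0$ is not repelling. Let $\rho$ be the largest radius with $m(\rho)=\rho$. For radii just above $\rho$ a single term $a_kz^k$ dominates, and $k\ge2$. The radii defined by $m(r_{j+1})=r_j$ decrease strictly to $\rho$. The boundary points of the disks $\{|z|<r_j\}$ are iterated preimages of $\zeta$, so they lie in $J$. It remains to rescale by an algebraic number of absolute value $\rho=|a_k|^{-1/(k-1)}$.\end{proof}

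\begin{lem}\label{ramified}Let $f$ satisfy the conclusion of Lemma~\ref{annulus}, and let $d$ be its degree. There is $c>0$ such that, for large $n$, at least $cd^{3n/4}$ points of $\Fix(f^n)$ have degree at least $ck^{n/4}$ over $\Q_p$.\end{lem}

\begin{proof}Write $|\cdot|_s$ for the Gauss norm of radius $e^s$, and regard $P_n$ and $Q_n$ as polynomials in $z$. Restricting the canonical local height to the points $|\cdot|_s$ gives a convex function $\gamma$ with
\[\log\max(|P_n|_s,|Q_n|_s)=d^n\gamma(s)+O(1).\]
Its second derivative is the image of the equilibrium measure under $\log|z|$. As the annulus meets $J$, the function $\gamma$ is not affine on $[0,s_0]$. So
\[\Delta=\gamma(0)-2\gamma(s_0/2)+\gamma(s_0)>0.\]
On $[0,s_0]$ we have $d\gamma(s)=\gamma(ks)+\log|Q_1|_s$, and the last term is affine because $f$ has no poles in the annulus. Put $s_t=s_0/k^t$. The corresponding second difference of $\gamma$ on $[0,s_t]$ is then $\Delta/d^t$.

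Let $\Phi_n=P_n-zQ_n$. We claim that $|\Phi_n|_s=\max(|P_n|_s,|zQ_n|_s)$ for $s\in[0,s_0]$. Otherwise $|f^n(z)/z-1|<1$ on some thin annulus $s'<\log|z|<s''$ inside the given one. Then $f^n$ is injective there, whereas $f$ is $k$-to-one there.

The second difference of $\log|\Phi_n|_s$ on $[0,s_t]$ is therefore $\Delta d^{n-t}+O(1)$. Only the zeros $x$ of $\Phi_n$ with $0<\log|x|<s_t$ contribute to it, and each contributes at most $s_0/2$. Any such $x$ generates an extension of $\Q_p$ with ramification index at least $(\log p)/s_t$. Now take $t=\lfloor n/4\rfloor$, and recall that multiplicities change the count by only $O(1)$.\end{proof}

The last case is good reduction, and here we use the curve $\Gamma_n$ itself. We also need Baker's estimate~\cite{Bak} for the normalized Arakelov--Green functions $g_v$ of $f$: for any $M\ge2$ distinct points, $\sum_{x\ne x'}g_v(x,x')\ge-C_vM\log M$. At a place of good reduction, $g_v=-\log\delta_v\ge0$, where $\delta_v$ is the chordal distance. For a Galois-stable set of preperiodic points, these sums, weighted by local degrees, add up to zero over all places. So at each place $v$ of good reduction,
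\begin{equation}\label{disc}\sum_{x\ne x'\in\Fix(f^n)}-\log\delta_v(x,x')\le Cnd^n.\end{equation}

\begin{prop}\label{good}Let $f\in\Qbar(z)$ be non-exceptional, with good reduction $\bar f$ and with all multipliers in a $p$-adic field $L$. Then $\bar f$ is purely inseparable.\end{prop}

\begin{proof}Suppose that $\bar f$ has separable degree at least $2$. Enlarge $L$ so that $f\in L(z)$, and let $q$ be the order of its residue field. Take $\Gamma_n$ and $E_n$ from Theorem~\ref{main}, let $N=n^C$ bound the bidegree, and put $X=\Fix(f^n)\setminus E_n$. Reducing a normalized equation of $\Gamma_n$ gives a curve $\overline\Gamma$ over $\overline{\mathbb F}_p$ of the same bidegree. Let $Q$ be the least power of $q$ greater than $N^d$, and let $\sigma\in\Gal(\overline L/L)$ reduce to $t\mapsto t^Q$.

For $x\in X$, the points $x$ and $\sigma x$ have the same multiplier. By Theorem~\ref{main}, the reduction of the cycle of $x$ contains a point $t$ such that, for some $0\le\ell\le n/2$,
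\begin{equation}\label{two}(t,\bar f^\ell(t)^Q)\in\overline\Gamma\qquad\text{or}\qquad(\bar f^\ell(t),t^Q)\in\overline\Gamma.\end{equation}
Neither relation holds identically in $t$. The first parametrizes the graph of a map of degree greater than $N$. The second parametrizes a curve with function field $\overline{\mathbb F}_p(t^r)$, where $r$ is a power of $p$ dividing the inseparable degree of $\bar f^\ell$. The two projections of this curve have degrees $d^\ell/r\ge2^\ell$ and $Q/r\ge Q/d^\ell$. If both were at most $N$, we would have $Q\le N^{1+\log_2d}\le N^d$.

Each relation in~\eqref{two} thus has at most $2NQd^{n/2}$ solutions, and $X$ occupies at most $n^Cd^{n/2}$ residue classes. But $\#X\ge d^n/2$ for large $n$. By the Cauchy--Schwarz inequality, at least $d^{3n/2}/n^C$ pairs of distinct points $x,x'\in X$ have the same reduction.

The conjugates over $L$ of a point of $X$ all share its multiplier, so its degree over $L$ is at most $n^C$. For each of the above pairs, the $p$-adic chordal distance $\delta_p$ therefore satisfies
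\[-\log\delta_p(x,x')\ge\frac{\log p}{[L(x,x'):\Q_p]}\ge n^{-C}.\]
Summing over these pairs contradicts~\eqref{disc} for large $n$.\end{proof}

\begin{proof}[Proof of Theorem~\ref{intromain}]Suppose that $f$ is not exceptional, and that a $p$-adic field $L$ contains its coefficients and multipliers. These assumptions persist under iteration and under conjugation over $\Qbar$, at the cost of enlarging $L$.

If $f$ has a classical repelling cycle, then Proposition~\ref{repelling} gives (2). If some conjugate has good reduction, then the conjugacy may be taken over the dense subfield $\Qbar$, and Proposition~\ref{good} gives (3). Otherwise, replace $f$ as in Lemma~\ref{annulus}. By Lemma~\ref{ramified}, for large $n$ some $x\in\Fix(f^n)\setminus E_n$ has exponentially many conjugates over $L$. They all have the same multiplier, contrary to part (2) of Theorem~\ref{main}.

Conversely, in case (1) the multipliers lie in a number field, and case (3) is Example~\ref{frob}. In case (2) the Julia set consists of classical points, so the Berkovich Fatou set is connected. By Proposition~\ref{facts} it is the basin of an attracting fixed point. Every other periodic point lies in $J\subset\PP(L)$. Adjoining that fixed point and the coefficients of $f$ to $L$ gives a $p$-adic field containing all multipliers.\end{proof}

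All three cases already occur among the quadratic polynomials $z^2+\lambda z$ with $\lambda\in\Qbar$. The exceptional ones have $\lambda\in\{0,\pm2,4\}$. If $|\lambda|>1$, the Julia set is a Cantor set in $\Q_p(\lambda)$. If $|\lambda|\le1$, the map has good reduction, which is purely inseparable exactly when $p=2$ and $|\lambda|<1$. For every remaining value of $\lambda$, the multipliers generate an infinite extension of $\Q_p$.

\begin{thebibliography}{99}

\bibitem{Bak} M. Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem{BR} M. Baker and R. Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.

\bibitem{Ben} R. L. Benedetto, \emph{Dynamics in one non-archimedean variable}, Grad. Stud. Math. 198, Amer. Math. Soc., 2019.

\bibitem{Bez} J.-P. B\'{e}zivin, \emph{Sur les points p\'{e}riodiques des applications rationnelles en dynamique ultram\'{e}trique}, Acta Arith. \textbf{100} (2001), 63--74.

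\bibitem{DS} T.-C. Dinh and N. Sibony, \emph{Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, Holomorphic dynamical systems, Lecture Notes in Math. 1998, Springer, 2010, 165--294.

\bibitem{EvS} A. Eremenko and S. van Strien, \emph{Rational maps with real multipliers}, Trans. Amer. Math. Soc. \textbf{363} (2011), 6453--6463.

\bibitem{FRL} C. Favre and J. Rivera-Letelier, \emph{\'{E}quidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

\bibitem{Hug} V. Huguin, \emph{Rational maps with rational multipliers}, J. \'{E}c. polytech. Math. \textbf{10} (2023), 591--599.

\bibitem{JX} Z. Ji and J. Xie, \emph{Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics}, Forum Math. Pi \textbf{11} (2023), e11.

\bibitem{JXZ} Z. Ji, J. Xie and G.-R. Zhang, \emph{Space spanned by characteristic exponents}, arXiv preprint, 2023.

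\bibitem{Lyu} M. Lyubich, \emph{Entropy properties of rational endomorphisms of the Riemann sphere}, Ergodic Theory Dynam. Systems \textbf{3} (1983), 351--385.

\bibitem{Mil} J. Milnor, \emph{On Latt\`{e}s maps}, Dynamics on the Riemann sphere, Eur. Math. Soc., 2006, 9--43.

\bibitem{PUZ} F. Przytycki, M. Urba\'{n}ski and A. Zdunik, \emph{Harmonic, Gibbs and Hausdorff measures on repellers for holomorphic maps, I}, Ann. of Math. \textbf{130} (1989), 1--40.

\bibitem{SUZ} L. Szpiro, E. Ullmo and S. Zhang, \emph{\'{E}quir\'{e}partition des petits points}, Invent. Math. \textbf{127} (1997), 337--347.

\bibitem{Xie} J. Xie, \emph{Algebraic dynamics of the lifts of Frobenius}, Algebra Number Theory \textbf{12} (2018), 1715--1748.

\bibitem{Yap} J. W. Yap, \emph{Quantitative equidistribution of small points for canonical heights}, arXiv preprint, 2024.

\bibitem{Yua} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. \textbf{173} (2008), 603--649.

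\bibitem{Zdu} A. Zdunik, \emph{Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. \textbf{99} (1990), 627--649.

\end{thebibliography}

\end{document}
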